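\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ou}{\mathcal{O}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\area}{area}

\title[Multiplicities and rigidity for the volume spectrum]{Multiplicities and rigidity for the volume spectrum of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

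\begin{document}

\begin{abstract}
We prove that the volume spectrum of a closed Riemannian surface contains three equal terms if and only if the surface is a Zoll sphere or a projective plane of constant curvature. It follows that the round projective plane is determined by any tail of its volume spectrum. Among surfaces it is determined by its area and two widths, whose order can be arbitrarily high.

We also prove that every metric on a closed surface of negative Euler characteristic has strictly increasing volume spectrum.
\end{abstract}

\maketitle

\section{Introduction}

We study what a coincidence among the min-max values of the length functional says about a Riemannian surface. All manifolds in this paper are smooth, closed and connected, and have dimension at least two.

The volume spectrum of $(M^{n+1},g)$, which goes back to Gromov \cite{gromov}, is the nondecreasing sequence of widths
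$$
\omega_p(M,g)=\inf_{\Phi\in\mathcal{P}_p}\ \sup_{x\in{\rm dmn}(\Phi)}{\bf M}(\Phi(x)),\qquad p\geq 1,
$$
where $\mathcal{P}_p$ is the class of $p$-sweepouts by modulo two hypersurfaces. Liokumovich, Marques and Neves \cite{lmn} established the Weyl law
\begin{equation}\label{weyl}
\lim_{p\to\infty}\omega_p(M,g)\,p^{-\frac{1}{n+1}}=a(n)\,{\rm vol}(M,g)^{\frac{n}{n+1}},\qquad a(n)>0.
\end{equation}

Chodosh and Mantoulidis \cite{cm} showed that each width of a surface is a sum of lengths of closed geodesics, and that the unit two-sphere has $\omega_p=2\pi\lfloor\sqrt p\rfloor$. Marx-Kuo observed in \cite{mk-zoll} that these values persist along deformations by Zoll metrics, that is, by metrics all of whose geodesics are simple, closed and of one length. In \cite{mk-rp2} he found that the curvature one metric $\overline g$ on $\RP^2$ satisfies
\begin{equation}\label{rp2}
\omega_p(\RP^2,\overline g)=2\pi d\qquad\text{for }2d^2-d\leq p\leq 2d^2+3d,\quad d\geq1 .
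\end{equation}

Ambrozio, Marques and Neves \cite{amn} proved that $(\RP^2,\overline g)$ is determined by its volume spectrum. Their main step is that a surface with $\omega_1=\omega_2=\omega_3$ is a Zoll sphere or a projective plane with systole $\omega_1/2$. They conclude with the Weyl law and Pu's inequality, and leave open whether such a projective plane has to be round (\cite{amn}, Remark 4.1). Martins \cite{martins} recently proved that a surface with $\omega_1=\omega_2=\omega_3=\omega_4$ is a round projective plane.

Both results concern the bottom of the spectrum. We prove that three equal widths are enough, wherever in the spectrum they occur.

\begin{thmA}
For a Riemannian surface $(M^2,g)$ the following are equivalent:
\begin{itemize}
\item[(i)] $\omega_p(M,g)=\omega_{p+2}(M,g)$ for some $p\geq1$;
\item[(ii)] $\omega_1(M,g)=\omega_3(M,g)$;
\item[(iii)] $(M,g)$ is a Zoll two-sphere or a projective plane of constant curvature.
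\end{itemize}
\end{thmA}

The case $p=1$ answers the question of \cite{amn}. The gap two in (i) is optimal. For each odd $p$ there are flat tori and flat Klein bottles with $\omega_p=\omega_{p+1}$, and there are non-round projective planes with $\omega_1=\omega_2$ (Remark \ref{sharp}).

Theorem A shows that very little of the spectrum is needed to recognize the projective plane, and that none of the low widths is needed.

\begin{thmB}
A Riemannian manifold $(M^{n+1},g)$ is isometric to $(\RP^2,\overline g)$ under either of the following hypotheses:
\begin{itemize}
\item[(a)] $M$ is a surface of area $2\pi$, and $\omega_p(M,g)=\omega_{p+2}(M,g)\in\pi\N$ for some $p\geq 1$;
\item[(b)] $\omega_k(M,g)=\omega_k(\RP^2,\overline g)$ for all $k$ in a set $I\subset\N$ such that
$$\limsup_{N\to\infty}N^{-1/2}\,\#\{k\in I:k\leq N\}=\infty.$$
\end{itemize}
\end{thmB}

By \eqref{rp2}, the round metric satisfies (a) whenever $2d^2-d\leq p\leq 2d^2+3d-2$. In (b) one can take for $I$ all sufficiently large integers, or the primes. The theorem of \cite{amn} is the case $I=\N$. We do not address the rigidity of the round metric on $\RP^n$ for $n\geq3$.

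On the remaining surfaces even two equal widths cannot occur.

\begin{thmC}
If $M^2$ has negative Euler characteristic, then $$\omega_p(M,g)<\omega_{p+1}(M,g)$$ for every metric $g$ and every $p\geq1$.
\end{thmC}

Hence the largest multiplicity in the volume spectrum of a surface is one if $\chi(M)<0$, and it is at most two unless the metric is Zoll. For Zoll metrics the multiplicities are unbounded, because the widths lie in an arithmetic progression and grow like $\sqrt p$.

Theorem A has counterparts for other min-max invariants. Mazzucchelli and Suhr \cite{ms} characterized Zoll spheres by the three Lusternik--Schnirelmann lengths. Cristofaro-Gardiner and Mazzucchelli \cite{cgm}, and Ginzburg, G\"urel and Mazzucchelli \cite{ggm}, gave spectral characterizations of Reeb flows with all orbits closed.

\subsection{Main ideas and plan of the paper}
Lusternik--Schnirelmann theory predicts that if $\omega_p=\omega_{p+k}=c$, then the set of critical points at level $c$ is topologically large. This principle was applied to the widths by Marques and Neves \cite{mn}. On surfaces, the Almgren--Pitts version gives information about stationary geodesic networks (see \cite{cm}). The argument of \cite{amn} reduces these networks to closed geodesics by constructing competing one-sweepouts, and for that reason it is tied to $\omega_1$.

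We prove the principle, for all $p$ and $k$, directly for the space $\K_c$ of unions of closed geodesics of total length $c$ together with a choice of a region that they bound modulo two. The statement is that there is no odd map $\K_c\to S^{k-1}$ (Theorem \ref{ls}). If there were one, we could raise the sine-Gordon energy by a small constant $\delta$ near $\K_c$ without changing the $p$-th min-max value in the limit. The perturbation is designed so that its critical points solve the sine-Gordon equation of a nearby conformal metric. It follows that $c-\delta$ is a sum of lengths of closed geodesics for all small $\delta$, which contradicts Sard's theorem. Playing a perturbation against the smallness of the set of critical values is an idea we take from \cite{imn}.

It remains to construct odd maps. As in \cite{ms}, we start from a tangent direction that the critical curves miss. If one geodesic does not close up within length $c$, then all the curves in $\K_c$ are transverse to an arc of it. Their positions along the arc define an odd map $\K_c\to S^1$, and this gives Theorem A. If $\chi(M)<0$, homotopies to hyperbolic geodesics single out one of the two bounded regions. This defines an odd map $\K_c\to S^0$ and gives Theorem C.

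Section 2 contains preliminaries. In Section 3 we adapt the regularity theorem of \cite{cm} to the solutions that arise here. The Lusternik--Schnirelmann theorem is proved in Section 4, Theorems A and B in Section 5, and Theorem C in Section 6.

\section{Preliminaries}

Let $(M^2,g)$ be a Riemannian surface. The space $\mathcal{Z}_1(M,\Z_2)$ of modulo two flat boundaries has the weak homotopy type of $\RP^\infty$. Let $\overline\lambda$ generate its first cohomology group with $\Z_2$ coefficients. A $p$-sweepout is a map $\Phi$ from a finite complex to $\mathcal{Z}_1(M,\Z_2)$ that is continuous in the flat topology, has no concentration of mass, and satisfies $\Phi^*(\overline\lambda^p)\neq0$. Requiring continuity in the ${\bf F}$-metric, as in \cite{amn}, gives the same widths (\cite{lmn}, Corollary 2.13).

We will use the following known results.
\begin{itemize}
\item Every $\omega_p(M,g)$ is a finite sum of lengths of closed geodesics (\cite{cm}, Theorem 1.2).
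\item A metric on $S^2$ with all geodesics closed is Zoll (Gromoll and Grove \cite{gg-zoll}). A metric on $\RP^2$ with all geodesics closed has constant curvature (Pries \cite{pries}).
\item A Zoll two-sphere with geodesics of length $\ell$ has area $\ell^2/\pi$ (Weinstein \cite{weinstein}).
\item Zoll two-spheres and round projective planes satisfy $\omega_1=\omega_3$ (\cite{amn}, Propositions 3.1 and 3.2).
\end{itemize}

\subsection{Unions of closed geodesics}
Let $\mathcal{M}$ be the space of finite nonnegative Radon measures on $M$ with the weak topology. The space $\X=\mathcal{M}\times L^2(M)$ is metrizable and carries the involution $(\mu,w)\mapsto(\mu,-w)$. The words even and odd for maps on $\X$ refer to this involution.

A closed geodesic is a unit speed geodesic $\gamma:\R/\ell\Z\to M$. It may have self-intersections and may be an iterate. We write $\mu_\gamma$ for the push-forward of arc length by $\gamma$. For $c>0$, let $\K_c\subset\X$ be the set of pairs $(\mu,w)$ with the following properties:
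\begin{itemize}
\item $\mu=\mu_{\gamma_1}+\dots+\mu_{\gamma_m}$, where the $\gamma_j$ are closed geodesics, not necessarily distinct, of total length $c$;
\item $w:M\setminus\spt\mu\to\{\pm1\}$ is locally constant, and
\begin{equation}\label{parity}
w(\beta(0))\,w(\beta(1))=(-1)^{\#\{(t,j,s)\,:\,\beta(t)=\gamma_j(s)\}}
\end{equation}
for every smooth path $\beta:[0,1]\to M$ that is transverse to all the $\gamma_j$ and has endpoints outside $\spt\mu$.
\end{itemize}
The measure $\mu$ determines the underlying primitive geodesics and their total multiplicities, so \eqref{parity} does not depend on how $\mu$ is decomposed. The set $\spt\mu$ is a finite graph. In particular it has zero area, and its complement has finitely many components.

\begin{lem}\label{compact}
The set $\K_c$ is compact. More precisely, every sequence $(\mu_i,w_i)\in\K_c$ has a subsequence converging to some $(\mu,w)\in\K_c$, along which the geodesics in $\mu_i$ converge smoothly to those of a decomposition of $\mu$. Along it, for each $x\notin\spt\mu$, we have $w_i(x)=w(x)$ for large $i$.
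\end{lem}

\begin{proof}
Closed geodesics have length at least twice the injectivity radius. So we can assume that the number of geodesics is constant and that their lengths and initial vectors converge. This defines $\mu$.

Pick a point in each component of $M\setminus\spt\mu$, and pass to a subsequence along which $w_i$ has a fixed value at each of these points. This defines $w$. A compact connected subset of a component misses $\spt\mu_i$ for large $i$. Hence $w_i=w$ for large $i$ on any compact subset of $M\setminus\spt\mu$, and $w_i\to w$ in $L^2$. Finally, \eqref{parity} passes to the limit because transverse intersections are stable.
\end{proof}

\begin{lem}\label{sard}
The set $\{c>0:\K_c\neq\emptyset\}$ has Lebesgue measure zero.
\end{lem}

\begin{proof}
Given integers $m,r$, consider the function $\sum_{j=1}^m\sum_{l\in\Z/r\Z}d(x_{j,l},x_{j,l+1})$. It is $C^\infty$ on the open subset of $M^{mr}$ where all these distances are positive and less than the injectivity radius. Any $m$ closed geodesics, each divided into $r$ equal arcs with $r$ large, give a critical point whose value is their total length. Apply Sard's theorem for each pair $(m,r)$.
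\end{proof}

\subsection{The sine-Gordon energy}
Fix a smooth even function $W:\R\to[0,\infty)$ such that $W(t)=1+\cos t$ for $|t|\leq\pi$, $W'(t)>0$ for $t>\pi$, and $W''$ is a positive constant for large $|t|$. Note that $\int_{-\pi}^\pi\sqrt{2W}=8$. For $u\in H^1(M)$ and $\eps>0$, set
$$
E_\eps(u)=\frac18\int_M\Big(\frac{\eps|\nabla u|^2}{2}+\frac{W(u)}{\eps}\Big),\qquad \mu_\eps(u)=\frac{W(u)}{4\eps}\,dA_g,
$$
and $s_\eps(u)=(\mu_\eps(u),u/\pi)$. The map $s_\eps:H^1(M)\to\X$ is continuous, and it takes $u\mapsto-u$ to the involution of $\X$.

Let $\A_p$ be the family of compact sets $A=-A\subset H^1(M)\setminus\{0\}$ for which the class of the double cover $A\to A/\pm$, in Alexander--Spanier cohomology with $\Z_2$ coefficients, has nonzero $p$-th power. We use two standard properties of this family (see \cite{fr}). It is preserved by odd continuous maps into $H^1(M)\setminus\{0\}$, and
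\begin{equation}\label{borsuk}
A\in\A_{p+k},\ \ f:A\to\R^k\text{ odd and continuous}\quad\Longrightarrow\quad f^{-1}(0)\in\A_p.
\end{equation}

\begin{thm}[Gaspar--Guaraco \cite{gaspar-guaraco}, Theorem 6.1; Dey \cite{dey}, Theorem 1.2]\label{comparison}
For each $p\geq1$, the numbers $c_\eps(p)=\inf_{A\in\A_p}\sup_AE_\eps$ converge to $\omega_p(M,g)$ as $\eps\to0$.
\end{thm}

The paper \cite{dey} is written for dimensions at least three. The comparison does not involve the regularity of minimal hypersurfaces, and it holds on surfaces as well; see Section 2.4 of \cite{cm}.

The next lemma is the usual Modica--Mortola compactness.

\begin{lem}\label{mm}
Suppose that $\eps_i\to0$, $\sup_iE_{\eps_i}(u_i)<\infty$ and $\mu_{\eps_i}(u_i)\to\mu$. Then a subsequence of $u_i/\pi$ converges in $L^2$ to a function with values $\pm1$ that is locally constant outside $\spt\mu$.
\end{lem}

\begin{proof}
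Since $(|t|-\pi)^2\leq CW(t)$, we have $|u_i|\to\pi$ in $L^2$. Let $\overline u_i$ be the truncation of $u_i$ to $[-\pi,\pi]$. By the Cauchy--Schwarz inequality, for any open set $\Omega$,
$$
\int_\Omega|\nabla(4\sin(\overline u_i/2))|\leq\int_\Omega\sqrt{2W(u_i)}\,|\nabla u_i|\leq C\big(\mu_{\eps_i}(u_i)(\Omega)\big)^{1/2}.
$$
The lemma follows from compactness and lower semicontinuity in $BV$.
\end{proof}

We will consider sequences of functions $u_i:M\to[-\pi,\pi]$ such that
\begin{equation}\label{sequence}
\begin{gathered}
\eps_i^2\Delta_gu_i=\rho_iW'(u_i),\qquad E_{\eps_i}(u_i)\to c>0,\\
\eps_i\to0,\qquad\rho_i\to1\text{ in }C^\infty(M).
\end{gathered}
\end{equation}
The equation is the phase transition equation of the metric $\rho_ig$. The following theorem is due to Hutchinson and Tonegawa (\cite{ht}, Theorem 1 and Proposition 4.3). For its Riemannian version, including smoothly converging metrics, see Appendix B of \cite{guaraco} and Appendix C of \cite{cm}.

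\begin{thm}\label{HT}
Assume \eqref{sequence}. After passing to a subsequence:
\begin{itemize}
\item[(a)] $\eps_i|\nabla u_i|^2/2-W(u_i)/\eps_i\to0$ in $L^1(M)$;
\item[(b)] the varifolds $V_i(\phi)=\frac18\int_M\eps_i|\nabla u_i|^2\phi(x,(\nabla u_i)^\perp)$ converge to a stationary integral one-varifold $V$;
\item[(c)] $u_i/\pi$ converges in $L^2$ to a $BV$ function $w$ with values $\pm1$. The multiplicity of $V$ is odd $\mathcal{H}^1$-almost everywhere on the reduced boundary of $\{w=1\}$, and even $\mathcal{H}^1$-almost everywhere off it.
\end{itemize}
\end{thm}

By (a) and (b), $\mu_{\eps_i}(u_i)\to\|V\|$ and $\|V\|(M)=c$. By Allard and Almgren \cite{aa}, $V$ is a finite network of geodesic edges, each with a constant positive integer multiplicity.

\section{Limits of solutions to the sine-Gordon equation}

In this section we prove the following.

\begin{prop}\label{limit}
Assume \eqref{sequence}. Then a subsequence of $s_{\eps_i}(u_i)$ converges in $\X$ to an element of $\K_c$.
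\end{prop}

For a fixed metric and solutions of bounded Morse index, the fact that $V$ is a union of closed geodesics is the regularity theorem of Chodosh and Mantoulidis \cite{cm}. They derive it from the integrability of the equation, through the work of Liu and Wei \cite{lw}. Our metrics vary and we do not keep track of the index, so we include a proof. It uses integrability in the form of the classical conservation laws obtained by expanding the B\"acklund transformation (see \cite{scm}).

\subsection{Conservation laws}
We first work at unit scale in the Euclidean plane, with $v=u+\pi$. Suppose that
\begin{equation}\label{sg}
\Delta v=\rho\sin v,\qquad0\leq v\leq2\pi,
\end{equation}
and that $\rho$ and all its derivatives are bounded. Constants may depend on these bounds. Put
$$
e=\tfrac12|\nabla v|^2+(1-\cos v),\quad\xi=\tfrac12|\nabla v|^2-(1-\cos v),\quad N(\zeta)^2=\int_{B_1(\zeta)}e.
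$$

By interior estimates, all derivatives of $v$ are bounded. The function $q=\sin(v/2)$ satisfies $2q^2=1-\cos v$ and the linear equation
$$\Delta q=\big(\rho\cos^2(v/2)-|\nabla v|^2/4\big)q.$$
So every derivative of $q$ on $B_{1/2}(\zeta)$ is bounded by a multiple of $N(\zeta)$. Interior estimates for $\nabla v$, using $\Delta v=2\rho\cos(v/2)\,q$, now give
\begin{equation}\label{elliptic}
|\sin(v/2)|+|\nabla^jv|\leq C_jN\qquad\text{for all }j\geq1.
\end{equation}

Write $\partial=\partial_x-i\partial_y$ and $\dbar=\partial_x+i\partial_y$, so that $\partial\dbar=\Delta$. There is a unique formal power series $\psi=\sum_{m\geq1}\psi_m\lambda^m$ such that
\begin{equation}\label{backlund}
\sin\psi=\lambda(\partial\psi-\partial v).
\end{equation}
Each $\psi_m$ is a universal polynomial in $\partial v,\dots,\partial^mv$ without constant term. Define
$$
P=1-\cos\psi=\sum_mP_m\lambda^m,\qquad Q=1-\cos(\psi-v)=\sum_mQ_m\lambda^m.
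$$

\begin{lem}\label{laws}
We have $|P_m|+|Q_m|\leq C_mN^2$ for all $m$, and for $n\geq1$,
$$
\big|\dbar P_{2n}-\partial(\rho Q_{2n-2})\big|\leq C_n\|\nabla\rho\|_{C^{2n}}N^2.
$$
\end{lem}

\begin{proof}
The first bound follows from \eqref{elliptic} and the identity
$$Q=(1-\cos v)+P\cos v-\sin\psi\sin v.$$

Let $D=\dbar\psi-\lambda\rho\sin(\psi-v)$. Applying $\dbar$ to \eqref{backlund} gives
$$\cos\psi\,\dbar\psi=\lambda(\partial\dbar\psi-\rho\sin v).$$
By \eqref{backlund} again,
$$
\partial\dbar\psi=\partial D+\lambda(\partial\rho)\sin(\psi-v)+\rho\cos(\psi-v)\sin\psi.
$$
Since $\sin v=\sin\psi\cos(\psi-v)-\cos\psi\sin(\psi-v)$, these two identities combine to
$$
D\cos\psi=\lambda\,\partial D+\lambda^2(\partial\rho)\sin(\psi-v).
$$
The series $\cos\psi$ has constant term $1$, so this determines the coefficients $D_m$ recursively. The coefficients of $\sin(\psi-v)$ and all their derivatives are $O(N)$ by \eqref{elliptic}. Therefore $|D_m|\leq C_m\|\nabla\rho\|_{C^m}N$.

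Finally, $\dbar P=\sin\psi\,(D+\lambda\rho\sin(\psi-v))$ and $\lambda\,\partial Q=\sin\psi\sin(\psi-v)$. Hence
$$
\dbar P-\lambda^2\partial(\rho Q)=D\sin\psi-\lambda^2(\partial\rho)Q,
$$
and we take the coefficient of $\lambda^{2n}$.
\end{proof}

Let $U(t)=4\arctan e^t$, so that $U'=2\sin(U/2)=2/\cosh t$ and $\int_\R(U')^2=8$. A \emph{kink} is a function $v=U(t)$, where $t$ is an affine function on the plane with $|\nabla t|=1$. Kinks solve \eqref{sg} with $\rho=1$.

Conversely, suppose that $0<v<2\pi$, $\Delta v=\sin v$ and $\xi=0$ on a ball. Then $t=U^{-1}(v)$ satisfies $|\nabla t|=1$ and $\Delta t=0$, so $2|\nabla^2t|^2=\Delta|\nabla t|^2=0$. Thus $v$ is a kink on that ball.

\begin{lem}\label{kink}
Let $v=U(t)$ be a kink, and let $\alpha=\partial t$. Then $P_{2n}$ and $Q_{2n-2}$ are functions of $t$ of size $O(e^{-2|t|})$, and
$$
\int_\R P_{2n}\,dt=\frac{4\alpha^{2n}}{2n-1},\qquad\int_\R Q_{2n-2}\,dt=\frac{4\alpha^{2n-2}}{2n-1}.
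$$
\end{lem}

\begin{proof}
The decay follows from Lemma \ref{laws}. With $\kappa=\alpha\lambda$, equation \eqref{backlund} reads $\sin\psi=\kappa(\psi'-U')$. We solve it for small real $\kappa=\tanh\beta$.

Let $A=U(t)/2$ and $B=U(t+2\beta)/2$. Then $A'=\sin A$, $B'=\sin B$, $\tan(A/2)=e^t$ and $\tan(B/2)=e^{t+2\beta}$. The last two identities give $\sin\frac{B-A}2=\kappa\sin\frac{A+B}2$, hence $\sin(B-A)=\kappa(\sin A+\sin B)$. So $\Psi=A-B$ solves $\sin\Psi=\kappa(\Psi'-U')$ and vanishes at $\kappa=0$. By uniqueness, $\psi$ is the Taylor series of $\Psi$ in $\kappa$.

Since $\tan(\Psi/2)=-\sinh\beta/\cosh(t+\beta)$, the substitution $T=\tanh(t+\beta)$ gives
$$
\int_\R(1-\cos\Psi)\,dt=\int_{-1}^1\frac{2\sinh^2\beta\,dT}{\cosh^2\beta-T^2\sinh^2\beta}=4\beta\tanh\beta=\sum_{n\geq1}\frac{4\kappa^{2n}}{2n-1}.
$$
The $\kappa$-derivatives of $1-\cos\Psi$ decay exponentially in $t$, uniformly for small $\kappa$. We can therefore compare Taylor coefficients, and this proves the first formula. Lemma \ref{laws} with $\rho=1$ gives $\alpha^{-1}P_{2n}'=\alpha Q_{2n-2}'$. Hence $P_{2n}=\alpha^2Q_{2n-2}$, which proves the second.
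\end{proof}

\subsection{Proof of Proposition \ref{limit}}
Let $V$ and $w$ be given by Theorem \ref{HT}, and let $x$ be a vertex of $V$. Take an isothermal coordinate $z$ centered at $x$, with $g=a(z)|dz|^2$ and $a(0)=1$. The tangent cone $\mathcal{C}$ of $V$ at $x$ consists of rays with distinct directions $e^{i\theta_l}$ and multiplicities $m_l$. The main point is to prove that $\mathcal{C}$ is invariant under $z\mapsto-z$.

Choose $r_i\to0$ slowly, and replace $u_i(z)$, $\eps_i$ and $\rho_i(z)$ by $u_i(r_iz)$, $\eps_i/r_i$ and $(a\rho_i)(r_iz)$. By a diagonal argument we obtain solutions of $\eps_i^2\Delta u_i=\rho_iW'(u_i)$ on Euclidean discs exhausting the plane, with the following properties:
\begin{itemize}
\item $\eps_i\to0$, and $\rho_i\to1$ in $C^\infty_{\rm loc}$;
\item the energy is locally bounded, and $\eps_i|\nabla u_i|^2/2-W(u_i)/\eps_i\to0$ in $L^1_{\rm loc}$;
\item the varifolds $V_i$ converge to $\mathcal{C}$.
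\end{itemize}
The functions $v_i(\zeta)=u_i(\eps_i\zeta)+\pi$ solve \eqref{sg} with coefficient $\rho_i(\eps_i\zeta)$. The measure $\eps_ie\,d\zeta$ corresponds to $(\eps_i|\nabla u_i|^2/2+W(u_i)/\eps_i)\,dx\,dy$, and similarly for $\xi$.

\medskip
{\bf Claim 1:} For every compact set $K$ and every $b\in(0,1)$,
$$
\limsup_{i\to\infty}\int_{K\cap\{|u_i|>\pi-b\}}\Big(\eps_i|\nabla u_i|^2+\frac{W(u_i)}{\eps_i}\Big)\leq C_Kb.
$$

Let $h$ be the odd function with $h(t)=bt/(\pi-b)$ on $[0,\pi-b]$ and $h(t)=\pi-t$ on $[\pi-b,\pi]$. Let $\eta$ be a cutoff function equal to $1$ on $K$. Test the equation with $\eta^2h(u_i)$. Since $h(t)\sin t\geq0$, we get
\begin{multline*}
\int_{\{|u_i|>\pi-b\}}\eta^2\Big(\eps_i|\nabla u_i|^2+\frac{\rho_i(\pi-|u_i|)|\sin u_i|}{\eps_i}\Big)\\
\leq\frac{b}{\pi-b}\int\eta^2\eps_i|\nabla u_i|^2+2b\int\eps_i|\eta\nabla\eta||\nabla u_i|.
\end{multline*}
The last integral is $O(\sqrt{\eps_i})$, and $1-\cos s\leq s\sin s$ for $0\leq s\leq1$. This proves the claim.

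\medskip
Fix $n\geq1$ and put $\alpha=\partial v/|\nabla v|$. Let $f[v]$ denote either of the two expressions
$$
P_{2n}-\frac{\alpha^{2n}|\nabla v|^2}{2(2n-1)},\qquad Q_{2n-2}-\frac{\alpha^{2n-2}|\nabla v|^2}{2(2n-1)},
$$
where the second term is zero if $\nabla v=0$. It depends continuously on finitely many derivatives of $v$, and $|f[v]|\leq CN^2$.

\medskip
{\bf Claim 2:} For every $\phi\in C_c^\infty(\R^2)$, we have $\eps_i\int\phi(\eps_i\zeta)f[v_i](\zeta)\,d\zeta\to0$.

\medskip
Let $k$ be a smooth even function supported in $B_1$ with integral $1$, and let $k_R=R^{-2}k(\cdot/R)$ for $R\geq1$. Write $B=B_{R+1}(\zeta)$ and $K=\spt\phi$. There is a constant $C$, independent of $R$, such that for $i$ large and $\zeta\in\eps_i^{-1}K$,
\begin{equation}\label{crude}
|k_R*f[v_i]|(\zeta)\leq CR^{-2}\int_Be .
\end{equation}
If $v$ is a kink, then $f[v]$ has zero integral in $t$ by Lemma \ref{kink}. So $f[v]=G'(t)$, where $|G|$ is bounded by a multiple of the energy density $e=4/\cosh^2t$. Moving the derivative onto $k_R$ and enlarging $C$, we get
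\begin{equation}\label{fine}
|k_R*f[v]|(\zeta)\leq\frac C2R^{-3}\int_Be\qquad\text{for every kink }v.
\end{equation}

We assert that for each $R\geq1$ and $b\in(0,1)$ there is $C'$ such that, for $i$ large and $\zeta\in\eps_i^{-1}K$,
\begin{equation}\label{pointwise}
|k_R*f[v_i]|(\zeta)\leq CR^{-3}\int_Be+CR^{-2}\int_{B\cap\{|v_i-\pi|>\pi-b\}}e+C'\int_B|\xi|.
\end{equation}
Otherwise there are $i_j\to\infty$ and points $\zeta_j$ at which \eqref{pointwise} fails with $C'=j$. By \eqref{crude}, the ball $B_{R+1}(\zeta_j)$ contains a point where $|v_{i_j}-\pi|\leq\pi-b$. A subsequence of $v_{i_j}(\zeta_j+\cdot)$ converges smoothly on compact sets to a solution of $\Delta v=\sin v$ that is not identically $0$ or $2\pi$. Hence $0<v<2\pi$ by the strong maximum principle. The left side of \eqref{pointwise} stays bounded, so $v$ has $\xi=0$ on $B_{R+1}(0)$ and is a kink there. But in the limit
$$|k_R*f[v]|(0)\geq CR^{-3}\int_{B_{R+1}(0)}e>0,$$
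which contradicts \eqref{fine}.

Integrate \eqref{pointwise} over $\eps_i^{-1}K$ and multiply by $\eps_i$. The energy bound, Claim 1 and the vanishing of the $\xi$ term give
$$
\limsup_{i\to\infty}\ \eps_i\int_{\eps_i^{-1}K}|k_R*f[v_i]|\leq C_K(R^{-1}+b).
$$
On the other hand, replacing $f[v_i]$ by $k_R*f[v_i]$ changes the integral in Claim 2 by $O(R\eps_i)$. Indeed, $\phi(\eps_i\,\cdot)$ differs from its convolution with $k_R$ by $O(R\eps_i)$, and $\eps_i\int|f[v_i]|$ is bounded on the region involved. Letting $R\to\infty$ and $b\to0$ proves Claim 2.

\medskip
Now multiply the expression estimated in Lemma \ref{laws} by $\phi(\eps_i\zeta)$ and integrate by parts. On the support of this function, all derivatives of $\rho_i(\eps_i\zeta)$ of positive order are $o(\eps_i)$, and $\eps_i\int N^2$ is bounded. Since $\rho_i\to1$, we obtain
$$
\eps_i\int\Big(P_{2n}\,(\dbar\phi)(\eps_i\zeta)-Q_{2n-2}\,(\partial\phi)(\eps_i\zeta)\Big)d\zeta\to0.
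$$
The function $\alpha^2$ depends only on the line $(\nabla v)^\perp$. So Claim 2 and the convergence $V_i\to\mathcal{C}$ give
$$
\int\big(\alpha^{2n}\,\dbar\phi-\alpha^{2n-2}\,\partial\phi\big)\,d\|\mathcal{C}\|=0 .
$$
On the ray with direction $e^{i\theta}$ we have $\alpha^2=-e^{-2i\theta}$, and the integrand equals
$$
(-1)^ne^{-i(2n-1)\theta}\big(e^{-i\theta}\dbar\phi+e^{i\theta}\partial\phi\big)=2(-1)^ne^{-i(2n-1)\theta}\,\partial_r\phi.
$$
Taking $\phi(0)=1$, we conclude that
$$\sum_lm_le^{-i(2n-1)\theta_l}=0\qquad\text{for every }n\geq1.$$
All odd Fourier coefficients of the real measure $\sum_lm_l\delta_{\theta_l}$ therefore vanish, and this measure is invariant under $\theta\mapsto\theta+\pi$.

Thus every edge of $V$ continues as a geodesic through each of its endpoints into an edge of the same multiplicity. There are finitely many edges, so $\|V\|$ is a sum of measures $\mu_{\gamma_j}$ of closed geodesics, of total length $c$. The function $w$ is locally constant outside $\spt\|V\|$ by Lemma \ref{mm}. By Theorem \ref{HT}(c), it changes sign exactly across the edges of odd multiplicity. Moving a transverse path slightly off the vertices does not change its number of crossings, so \eqref{parity} holds. Hence $s_{\eps_i}(u_i)\to(\|V\|,w)\in\K_c$. \qed

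\section{Lusternik--Schnirelmann theory for closed geodesics}

The three main theorems rest on the following result. We use the convention $S^{-1}=\emptyset$, so for $k=0$ it says that $\K_{\omega_p}\neq\emptyset$.

\begin{thm}\label{ls}
Let $p\geq1$ and $k\geq0$, and suppose that $\omega_p(M,g)=\omega_{p+k}(M,g)=c$. Then there is no continuous odd map $\K_c\to S^{k-1}$.
\end{thm}

The proof uses a cutoff function around $\K_c$. This function has to depend on both $\mu$ and $w$, because of the parity condition. On functions of bounded energy, however, we arrange that its derivative involves only $\mu$. Adding it to the energy then has the effect of a conformal change of the metric.

\begin{lem}\label{cutoff}
Let $\Ou\subset\X$ be an open set that contains $\K_c$ and is invariant under the involution, and let $\Lambda>0$. There exist a continuous even function $\Xi:\X\to[0,1]$, an open set $\Ou'\supset\K_c$, a bounded subset $\mathcal{T}$ of a finite-dimensional subspace of $C^\infty(M)$, and $\eps_0>0$, such that:
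\begin{itemize}
\item[(a)] $\Xi=0$ outside $\Ou$, and $\Xi=1$ on $\Ou'$;
\item[(b)] $\Xi\circ s_\eps$ is of class $C^1$ on $H^1(M)$, and on bounded sets its derivative is represented by functions bounded in $L^2(M)$;
\item[(c)] if $\eps<\eps_0$ and $E_\eps(u)\leq\Lambda$, then there is $\tau\in\mathcal{T}$ such that
$$
d(\Xi\circ s_\eps)_u(h)=\frac1{4\eps}\int_M\tau\,W'(u)\,h\qquad\text{for all }h\in H^1(M),
$$
with $\tau=0$ if $s_\eps(u)\in\Ou'$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $(\mu_0,w_0)\in\K_c$. Only finitely many functions with values $\pm1$ are locally constant outside $\spt\mu_0$. Choose $r>0$ so that $w_0$ is the only one in the closed $L^2$-ball $\overline B_{2r}(w_0)$, and so that $\mathcal{N}\times\overline B_{2r}(w_0)\subset\Ou$ for some neighborhood $\mathcal{N}$ of $\mu_0$. If $\mathcal{N}$ and $\eps$ are small enough, then
\begin{equation}\label{gap}
E_\eps(u)\leq\Lambda,\quad\mu_\eps(u)\in\mathcal{N}\quad\Longrightarrow\quad\|u/\pi-w_0\|_{L^2}\notin[r,2r].
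\end{equation}
Otherwise Lemma \ref{mm} would produce one of those finitely many functions at distance between $r$ and $2r$ from $w_0$.

The weak topology is generated by integration against smooth functions. Hence there are $\phi_1,\dots,\phi_L\in C^\infty(M)$ and $A\in C_c^\infty(\R^L,[0,1])$ such that
$$a(\mu)=A\Big(\int\phi_1\,d\mu,\dots,\int\phi_L\,d\mu\Big)$$
equals $1$ at $\mu_0$ and vanishes outside $\mathcal{N}$. Let $b(w)=B(\|w-w_0\|^2_{L^2}/r^2)$, where $B:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$.

By compactness of $\K_c$, there are finitely many such pairs $(a_j,b_j)$ for which
$$
S(\mu,w)=\sum_ja_j(\mu)\big(b_j(w)+b_j(-w)\big)
$$
exceeds $1/2$ on $\K_c$. Choose $\eps_0$ so that \eqref{gap} holds for each of them when $\eps<\eps_0$. Let $\theta:\R\to[0,1]$ be smooth, with $\theta(0)=0$ and $\theta=1$ on $[1/2,\infty)$. Set $\Xi=\theta\circ S$ and $\Ou'=\{S>1/2\}$.

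Properties (a) and (b) are clear. For (c), apply \eqref{gap} to $u$ and to $-u$. It shows that, for each $j$, either $a_j(\mu_\eps(u))=0$ or the derivative of $b_j$ vanishes at both $u/\pi$ and $-u/\pi$. So only the derivatives of the $a_j$ contribute. By the chain rule, $\tau$ is a linear combination of the finitely many functions $\phi_l$, with coefficients bounded independently of $u$ and $\eps$. All these coefficients contain the factor $\theta'(S)$, which vanishes on $\Ou'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ls}]
Suppose that such a map exists. Extend it by Tietze's theorem and take the odd part of the extension. This gives a continuous odd map $\Theta:\X\to\R^k$ with no zeros on $\K_c$. Apply Lemma \ref{cutoff} with $\Ou=\{\Theta\neq0\}$ and $\Lambda=c+1$. For $0<\delta<1$, define
$$
F_{\eps,\delta}=E_\eps+\delta\,\Xi\circ s_\eps,\qquad d_{\eps,\delta}=\inf_{A\in\A_p}\sup_AF_{\eps,\delta}.
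$$

If $A\in\A_{p+k}$, then $Z=\{u\in A:\Theta(s_\eps(u))=0\}$ belongs to $\A_p$ by \eqref{borsuk}, and $F_{\eps,\delta}=E_\eps$ on $Z$. Since $F_{\eps,\delta}\geq E_\eps$ everywhere, it follows that
$$
c_\eps(p)\leq d_{\eps,\delta}\leq c_\eps(p+k).
$$
By Theorem \ref{comparison} and the hypothesis,
\begin{equation}\label{level}
d_{\eps,\delta}\to c\quad\text{as }\eps\to0,\text{ uniformly in }\delta.
\end{equation}

The functional $F_{\eps,\delta}$ is even and of class $C^1$, and its sublevel sets are bounded in $H^1(M)$. Its derivative at $u$ is $\frac\eps8\langle u,\cdot\rangle_{H^1}$ plus a term represented by a function that stays bounded in $L^2$ on bounded sets. By Rellich's theorem, it satisfies the Palais--Smale condition.

For small $\eps$ we have $d_{\eps,\delta}<\Lambda<E_\eps(0)$. So odd deformations that do not increase $F_{\eps,\delta}$ keep almost optimal sets away from $0$, and hence in $\A_p$. The deformation lemma gives a critical point $u=u_{\eps,\delta}$ with $F_{\eps,\delta}(u)=d_{\eps,\delta}$. As $E_\eps(u)\leq\Lambda$, Lemma \ref{cutoff}(c) shows that
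\begin{equation}\label{euler}
\eps^2\Delta_gu=(1+2\delta\tau)\,W'(u)\qquad\text{for some }\tau\in\mathcal{T}.
\end{equation}
The function $u$ is smooth. For small $\delta$ the factor $1+2\delta\tau$ is positive, so $|u|\leq\pi$ by the maximum principle.

\medskip
{\bf Claim:} There is $\delta_0\in(0,c)$ such that $s_\eps(u_{\eps,\delta})\in\Ou'$ whenever $\eps,\delta<\delta_0$.

\medskip
If not, there are $\eps_i,\delta_i\to0$ such that $u_i=u_{\eps_i,\delta_i}$ has $s_{\eps_i}(u_i)\notin\Ou'$. The coefficients in \eqref{euler} converge to $1$ in $C^\infty(M)$, and $E_{\eps_i}(u_i)\to c$ by \eqref{level}. By Proposition \ref{limit}, a subsequence of $s_{\eps_i}(u_i)$ converges to a point of $\K_c$. This is impossible, since $\Ou'$ is an open set containing $\K_c$.

\medskip
Now fix $\delta<\delta_0$ and let $\eps\to0$. By the claim, $u_{\eps,\delta}$ solves \eqref{euler} with $\tau=0$, and
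$$E_\eps(u_{\eps,\delta})=d_{\eps,\delta}-\delta\to c-\delta.$$
Proposition \ref{limit} gives $\K_{c-\delta}\neq\emptyset$. This holds for every $\delta\in(0,\delta_0)$, which contradicts Lemma \ref{sard}.
\end{proof}

\section{Rigidity for the volume spectrum}

In this section we prove Theorems A and B. The first step is to construct a circle-valued odd map.

\begin{prop}\label{circle}
Suppose that some unit speed geodesic of $(M^2,g)$ has no period in $(0,c]$. Then there is a continuous odd map $\K_c\to S^1$.
\end{prop}

\begin{proof}
Let $\sigma:[0,3]\to M$ be a short embedded arc of this geodesic, parametrized with constant speed. Let $(\mu,w)\in\K_c$, with $\mu=\sum_j\mu_{\gamma_j}$. Each $\gamma_j$ has length at most $c$. By uniqueness of geodesics, it is nowhere tangent to $\sigma$. Thus
$$
m(t)=\#\{(j,s):\gamma_j(s)=\sigma(t)\}
$$
is finite, is nonzero for only finitely many $t$, and depends only on $\mu$.

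Fix a continuous function $f:[0,3]\to[0,1]$ with $f=0$ on $[0,1]$ and $f=1$ on $[2,3]$. Choose $b\in(2,3)$ with $\sigma(b)\notin\spt\mu$, and define
$$
\Theta(\mu,w)=w(\sigma(b))\,\exp\Big(i\pi\sum_{t<b}m(t)f(t)\Big)\in S^1.
$$
If $b$ is replaced by another admissible value $b'>b$, then both factors are multiplied by $(-1)^{\sum_{b<t<b'}m(t)}$, the first one because of \eqref{parity}. So $\Theta$ does not depend on $b$. It is clearly odd.

To prove continuity, let $(\mu_i,w_i)\to(\mu,w)$ in $\K_c$. Every subsequence has a further subsequence as in Lemma \ref{compact}. Choose $a\in(0,1)$ and $b\in(2,3)$ with $\sigma(a),\sigma(b)\notin\spt\mu$. Along that subsequence $w_i(\sigma(b))=w(\sigma(b))$ for large $i$. By transversality, the crossings of $\mu_i$ with $\sigma([a,b])$ converge to those of $\mu$, counted with multiplicity. Crossings in $[0,a]$ do not contribute to the sum. Hence $\Theta(\mu_i,w_i)\to\Theta(\mu,w)$.
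\end{proof}

\begin{proof}[Proof of Theorem A]
The implication (iii)$\Rightarrow$(ii) is given by Propositions 3.1 and 3.2 of \cite{amn}, and (ii)$\Rightarrow$(i) is trivial.

Assume that $\omega_p=\omega_{p+2}=c$. By Theorem \ref{ls} with $k=2$, there is no continuous odd map $\K_c\to S^1$. By Proposition \ref{circle}, every geodesic of $(M,g)$ is closed and has a period at most $c$.

Suppose that $\chi(M)\leq0$. Then $M$ or its orientable double cover is an orientable surface of positive genus on which every geodesic has a period at most $2c$. Each of the infinitely many primitive integral homology classes of this surface contains a closed geodesic. Such a geodesic is not an iterate, so its length is at most $2c$. This is impossible, since loops of bounded length represent finitely many homology classes.

Hence $M$ is $S^2$ or $\RP^2$. In the first case $g$ is Zoll by \cite{gg-zoll}. In the second it has constant curvature by \cite{pries}.
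\end{proof}

\begin{proof}[Proof of Theorem B]
Assume (a). By Theorem A, $(M,g)$ is a Zoll sphere or a projective plane of constant curvature. On a Zoll sphere of area $2\pi$, the geodesics have length $\sqrt2\,\pi$ by \cite{weinstein}. All its widths then belong to $\sqrt2\,\pi\N$, which is disjoint from $\pi\N$. So $M$ is a projective plane of constant curvature, and the curvature is one because the area is $2\pi$.

Assume (b). The set $I$ is infinite, so the Weyl law \eqref{weyl} along $I$ shows that $M$ is a surface of area $2\pi$. The widths $\omega_k(\RP^2,\overline g)$ belong to $\pi\N$, and by \eqref{weyl} they take $O(\sqrt N)$ distinct values for $k\leq N$. By the hypothesis on $I$, some value is taken at three indices of $I$. Let $p$ be the smallest of them. By monotonicity, $\omega_p(M,g)=\omega_{p+2}(M,g)\in\pi\N$, and (a) applies.
\end{proof}

\begin{rmk}
The same argument shows that a manifold whose widths agree with those of the unit two-sphere on such a set $I$ is a Zoll sphere with geodesics of length $2\pi$. Here the excluded case is the round projective plane of area $4\pi$, whose widths lie in $\sqrt2\,\pi\N$.
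\end{rmk}

\begin{rmk}\label{sharp}
The equality $\omega_p=\omega_{p+1}$ does not imply that the metric is Zoll.

Let $j\geq1$ and $L>2j$. Let $M$ be the quotient of the flat plane by the maps $(x,y)\mapsto(x+1,y)$ and $(x,y)\mapsto(\pm x,y+L)$, which is a torus or a Klein bottle according to the sign. Nonzero $L$-periodic real trigonometric polynomials in $y$ of degree at most $j$ are parametrized up to scale by $\RP^{2j}$. The boundaries of their negative sets form a $2j$-sweepout of mass at most $2j$.

So for $p\leq2j$ we have $\omega_p<L$, and all geodesics in an element of $\K_{\omega_p}\neq\emptyset$ are horizontal. By \eqref{parity} along the loop $x=0$, their total length is an even integer. By Theorem A each value occurs at most twice. Therefore
$$\omega_{2l-1}=\omega_{2l}=2l\qquad\text{for }1\leq l\leq j.$$
(For the widths of general flat tori, see Sun \cite{sun}.)

For an example on $\RP^2$, we adapt a construction in Section 7 of \cite{amn}. Take polar coordinates $(r,\theta)$ around $o=[0:0:1]$. Let $g=\overline g+\phi\,d\theta^2$, where $\phi\geq0$ is smooth, nonzero, and supported in a small ball that does not contain $o$. Since $g\geq\overline g$, we have $\omega_1(g)\geq2\pi$. Projective lines through $o$ still have length $\pi$. So the quadratic forms in the first two homogeneous coordinates define a two-sweepout of mass at most $2\pi$, and $\omega_1(g)=\omega_2(g)=2\pi$. The metric $g$ has curvature one on an open set and area greater than $2\pi$, so its curvature is not constant.
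\end{rmk}

\section{Surfaces of negative Euler characteristic}

By Theorem \ref{ls} with $k=1$, Theorem C is a consequence of the next proposition.

\begin{prop}
If $\chi(M)<0$, then for every metric $g$ and every $c>0$ there is a continuous odd map $\K_c\to\{\pm1\}$.
\end{prop}

\begin{proof}
Fix an auxiliary hyperbolic metric on $M$ and a point $x_*\in M$. For a noncontractible loop $\gamma$, let $\gamma^*$ be the hyperbolic closed geodesic freely homotopic to $\gamma$. For a contractible loop, let $\gamma^*$ be the constant loop at $x_*$. Loops of $g$-length at most $c$ lie in finitely many free homotopy classes. So there is an open disc $D\subset M$ that is disjoint from $\gamma^*$ for all such loops $\gamma$.

Let $\gamma$ be a smooth loop of length at most $c$, and let $x\in D$ be a point not on $\gamma$. A homotopy from $\gamma$ to $\gamma^*$ is a map of pairs
$$(S^1\times[0,1],\,S^1\times\{0,1\})\to(M,\,M\setminus\{x\}).$$
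Let $J(\gamma,x)\in H_2(M,M\setminus\{x\};\Z_2)=\Z_2$ be the image of the fundamental class. For a generic homotopy, it is the number of preimages of $x$ modulo two.

This number does not depend on the homotopy. Indeed, two homotopies glue to a map from a torus to $M$, after inserting a reparametrization of $\gamma^*$, which misses $x$. Abelian subgroups of $\pi_1(M)$ are cyclic, so this map lifts to a noncompact covering of $M$. Its degree modulo two is therefore zero.

The following properties hold for loops of length at most $c$.
\begin{itemize}
\item[(1)] $J(\gamma,x)$ does not depend on the parametrization or the orientation of $\gamma$. The $m$-th iterate satisfies $J(\gamma^m,x)=mJ(\gamma,x)$, as one sees by composing a homotopy with the $m$-fold covering of $S^1$.
\item[(2)] If $x,x'$ are joined by a path in $D$ transverse to $\gamma$, then $J(\gamma,x)+J(\gamma,x')$ is the number of crossings with $\gamma$ modulo two. This is because the homotopy is a two-chain with boundary $\gamma+\gamma^*$, and $\gamma^*$ misses $D$.
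\item[(3)] $J(\gamma,x)$ is unchanged by a homotopy of $\gamma$ that misses $x$.
\end{itemize}

For $(\mu,w)\in\K_c$ with $\mu=\sum_j\mu_{\gamma_j}$, choose $x\in D\setminus\spt\mu$ and define
$$
\Theta(\mu,w)=w(x)\,(-1)^{\sum_jJ(\gamma_j,x)}.
$$
By (1), this does not depend on the decomposition of $\mu$. By (2) and \eqref{parity}, it does not depend on $x$. By (3) and Lemma \ref{compact}, the map $\Theta$ is continuous. Since $\Theta(\mu,-w)=-\Theta(\mu,w)$, the proposition is proved, and with it Theorem C.
\end{proof}

\end{document}
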